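\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\git}{/\mkern-6mu/}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Simple Quantisations]{Simple Quantisations via\\
Finite-Dimensional Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that the canonical quantisation of a conical symplectic
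singularity is a simple ring, and that so is the ring of differential
operators on the quotient of a vector space by a reductive group. This paper
lifts both questions to a flat hyperK\"ahler space, where simplicity is
deduced from the convergence of a Gaussian integral built from the radial
function. The first conjecture is proved for all Nakajima quiver varieties.
The second is proved under an explicit inequality on weights. In particular,
it holds for every representation of a simply-laced simple group of adjoint
type and, up to trivial summands, for all but finitely many representations
of any simple group.
\end{abstract}

\maketitle

\section{Introduction}

The Weyl algebra is a simple ring, and two conjectures predict that this
property survives on singular cones. The older one goes back to Levasseur
and Stafford \cite{LS} (see also \cite{SV}). It asserts that the ring of
differential operators on $U\git G$ is simple for every representation $U$
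of a complex reductive group~$G$. This is known for finite groups \cite{Wa},
for the classical rings of invariants \cite{LS} and for tori \cite{MV}.
Further cases, mainly for groups of small rank, are due to Van den Bergh
\cite{VdB} and Schwarz \cite{Sc}. Smith and Van den Bergh \cite{SV} proved an
analogue for linearly reductive groups in positive characteristic.

The second conjecture, of Losev, Mason-Brown and Matvieievskyi \cite{LMM},
says that the canonical quantisation of a conical symplectic singularity is
simple. It is known for nilpotent orbits and their covers \cite{LMM,MM}. The
hypertoric case follows from \cite{MV}, and Losev \cite{Lo2} determined the
ideals for the quiver with one vertex and one loop. Bezrukavnikov and Losev
\cite{BL} counted finite-dimensional modules for quivers of finite type and
some of affine type. We know of no earlier proof of simplicity for general
quivers.

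Both questions concern reductions of a flat space. Kobak and Swann \cite{KS}
found hyperK\"ahler potentials for nilpotent orbits of arbitrarily high
cohomogeneity by doing the work before reduction. There the potential is just
the radial function~$r^2$, and it can be evaluated by diagonalising a
Hermitian matrix. The radial function also appears in our treatment of
simplicity. We lift the quantised algebra to a module over the Weyl algebra, attached
to the graph of the group action, and integrate $e^{-r^2}$ over that graph.
Diagonalising $g^*g$ decides when the integral converges. When it does, the
decomposition theorem shows that the lifted module is semisimple, and this
controls every ideal of the quotient.

The resulting criterion, Theorem~\ref{t:main}, applies to any quaternionic
representation of a compact connected group and requires neither flatness of
the moment map nor a symplectic resolution. It settles the conjecture of
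\cite{LMM} for all Nakajima quiver varieties, including those of wild quivers
and quivers with loops. It also proves the Levasseur--Stafford conjecture for
all representations of the adjoint simple groups of types $A$, $D$ and $E$,
for all but finitely many representations without trivial summands of any
simple group, and for invariants of forms of any degree. Neither conjecture
is proved here in its full generality.

Several ingredients are borrowed. The function $\Delta$ in our criterion is
that of Gaiotto and Witten \cite{GW}, and a similar quantity occurs in the
exactness theorem of McGerty and Nevins \cite{MN}. The Gaussian integral is
the sphere partition function of gauge theory, which is used in
\cite{Ga,GHRWZ} to construct positive traces. The relation between
square-integrability and minimal extensions of $\cD$-modules is classical,
cf.~\cite{BK}. What is new is the use of that integral to control ideals.

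Section~\ref{s:back} sets up the lift to flat space and proves a general
result on square-integrable forms. In section~\ref{s:pol} we obtain the
criterion for representations with an invariant polarisation, and in
section~\ref{s:gen} we remove that assumption. Quiver varieties are treated in
section~\ref{s:quiver} and differential operators in section~\ref{s:diff}.
These two applications do not depend on section~\ref{s:gen}.

\section{Background and Preliminary Results}
\label{s:back}

Varieties and $\cD$-modules are algebraic over~$\C$, and \cite{HTT} is our
reference for the standard theory. Direct images are taken for right modules.
On a reductive group or a vector space we pass between left and right modules
by means of an invariant volume form. Ideals are two-sided unless stated
otherwise.

\subsection{Quantised HyperK\"ahler Quotients}
Let a compact connected group $H$ act linearly on $W=\mathbb H^n$, preserving
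the flat hyperK\"ahler structure. Distinguishing one complex structure makes
$W$ a complex symplectic representation of $G=H^\C$. Its Weyl algebra $\D$ is
filtered, with associated graded algebra $\C[W]$, and $G$ acts on it by
automorphisms $a\mapsto g\cdot a$. Symmetrising the complex moment map
$\mu_\C$ gives a Lie algebra homomorphism $\hat\mu\colon\g\to\D$ with
$[\hat\mu(\xi),a]=\xi\cdot a$. For $\chi\in(\g^*)^G$ put
\[
 \mu_\chi=\hat\mu-\chi,\qquad
 A_\chi=\D^G\big/\bigl(\D\,\mu_\chi(\g)\bigr)^G .
\]
When $\mu_\C$ is flat, the associated graded algebra of $A_\chi$ is
$\C[\mu_\C^{-1}(0)]^G$, so $A_\chi$ quantises the hyperK\"ahler quotient of
$W$ by~$H$.

Let $T\subset G$ be the complexification of a maximal torus of $H$, and let
$\mathfrak a$ be the real span of its cocharacters. Write
$\pm w_1,\dots,\pm w_n$ for the weights of $W$ and $\alpha$ for the roots
of~$G$. Define
\[
 \Delta(\lambda)=\tfrac12\sum_{i=1}^n\abs{w_i(\lambda)}
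 -\sum_{\alpha>0}\abs{\alpha(\lambda)},\qquad \lambda\in\mathfrak a .
\]
Our basic hypothesis will be
\begin{equation}
 \label{e:hyp}
 \abs{\re\chi(\lambda)}<\Delta(\lambda)
 \qquad\text{for all non-zero $\lambda\in\mathfrak a$.}
\end{equation}

We say that an algebra $A$ is \emph{semisimple as a bimodule} if every ideal
$J$ has a complementary ideal~$J'$. This property passes to quotients. Since
$JJ'=0$, a domain with this property is a simple ring.

\subsection{The Lift to Flat Space}
\label{s:lift}
Let $\cK=\C[G]\otimes\D$ be the space of regular maps $F\colon G\to\D$. For
$a,b\in\D$ and $\xi\in\g$ set
\begin{equation}
 \label{e:K}
 \begin{split}
 (aFb)(g)&=a\,F(g)\,(g\cdot b),\\
 (\nabla_\xi F)(g)&=\tfrac{d}{dt}F(e^{t\xi}g)\big|_{t=0}+F(g)\,\mu_\chi(\xi).
 \end{split}
\end{equation}
One may think of $F$ as $F(g)\hat g$, where the symbol $\hat g$ obeys
\begin{equation}
 \label{e:ghat}
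 \hat g\,b=(g\cdot b)\,\hat g,\qquad
 \tfrac{d}{dt}\widehat{e^{t\xi}g}\,\big|_{t=0}=\mu_\chi(\xi)\,\hat g .
\end{equation}
The identity $[\mu_\chi(\xi),b]=\xi\cdot b$ shows that $\nabla$ commutes with
the bimodule structure, and $\nabla$ is flat because $\mu_\chi$ is a Lie
algebra homomorphism. Now $R=\D\otimes\D^{\mathrm{op}}$ is the ring of
differential operators on a vector space $P$ of dimension~$2n$. Thus $\cK$ is
a $\cD$-module on $G\times P$.

\begin{lemma}
 \label{l:simple}
 The $\cD$-module $\cK$ is simple and holonomic.
\end{lemma}

\begin{proof}
A submodule is an ideal of the algebra $\C[G]\otimes\D$. As $\D$ is central
simple, it has the form $I\otimes\D$ with $I$ an ideal of $\C[G]$. Stability
under $\nabla$ makes $I$ stable under all vector fields, so $I$ is $0$
or~$\C[G]$.

Choose a finite-dimensional translation-invariant generating subspace
$E\subset\C[G]$ containing $1$ and the matrix coefficients of~$W$. Filter
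$\cK$ by the spaces $E^k\otimes\D_{\leqslant k}$. The operators from $E$, the
$\nabla_\xi$ and the generators of $R$ raise $k$ by at most~$2$. Hence the
Gelfand--Kirillov dimension of $\cK$ is at most $\dim G+2n=\dim(G\times P)$.
\end{proof}

The zeroth direct image of $\cK$ under $G\times P\to P$ is the $\D$-bimodule
\[
 \cA=\cK/\nabla_\g\cK .
\]
Denote by $\mathbf 1\in\cA$ the class of the constant function~$1$.

\begin{proposition}
 \label{p:descent}
 If $\D\mathbf 1\D\subset\cA$ is a semisimple $\D$-bimodule, then $A_\chi$ is
 semisimple as a bimodule.
\end{proposition}

\begin{proof}
The group $G\times G$ acts rationally on $\cK$ by
\begin{equation}
 \label{e:action}
 \bigl((h,k)F\bigr)(g)=h\cdot F(h^{-1}gk).
\end{equation}
This action preserves $\nabla_\g\cK$, and it sends $aFb$ to
$(h\cdot a)\bigl((h,k)F\bigr)(k\cdot b)$.

The first factor has derivative $F\mapsto\mu_\chi(\xi)F-\nabla_\xi F$. For the
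second, write $\Ad_g\xi=\sum c_l(g)\xi_l$ in a basis of~$\g$. Invariant vector
fields on $G$ are divergence-free, so the derivative is
$F\mapsto\sum\nabla_{\xi_l}(c_lF)-F\mu_\chi(\xi)$, the last product being the
right action in~\eqref{e:K}. On $\cA$ the Lie algebra of $G\times G$ therefore
acts by elements of~$R$. As $G$ is connected, every sub-bimodule of $\cA$ is
stable under $G\times G$.

Taking invariants is exact. The second factor commutes with each
$\nabla_\xi$, and its invariants in $\cK$ are the constant maps. Its
invariants in $\cA$ are thus $\D/\D\mu_\chi(\g)$. Consequently
\[
 \cA^{G\times G}=\D^G\mathbf 1=A_\chi
\]
as $\D^G$-bimodules.

Let $J\subset A_\chi$ be an ideal, and choose a sub-bimodule $C$ with
$\D\mathbf 1\D=\D J\D\oplus C$. Averaging over $H\times H$ gives
$(\D J\D)^{G\times G}=\D^GJ\D^G=J$. Hence $A_\chi=J\oplus C^{G\times G}$, and
the second summand is an ideal.
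\end{proof}

\subsection{Square-Integrable Forms}
Let $f\colon Z\to Y$ be a morphism of smooth varieties and $\mathcal M$ a
right $\cD$-module on~$Z$. The canonical section of the transfer bimodule
sends a global section $e$ of $\mathcal M$ to a section $[e]$ of
$\mathcal H^0f_+\mathcal M$. This construction is functorial in $\mathcal M$
and compatible with composition of morphisms.

We use the decomposition theorem in the following form.

\begin{theorem}[Mochizuki {\cite[\S19.4]{Mo}}]
 \label{t:dec}
 If $f$ is a projective morphism of smooth quasi-projective varieties and
 $\mathcal M$ is a simple holonomic $\cD$-module, then every
 $\mathcal H^if_+\mathcal M$ is semisimple.
\end{theorem}

Suppose $\phi_1,\dots,\phi_m$ are invertible regular functions on $Z$ and
$s\in\C^m$. The formal product $\phi^s=\prod\phi_l^{s_l}$ defines a right
$\cD$-module $\omega_Z\phi^s$ of rank one. We put
$\abs{\phi^s}=\prod\abs{\phi_l}^{\re s_l}$, and write $\abs\eta^2$ for the
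measure defined by a holomorphic volume form~$\eta$.

\begin{proposition}
 \label{p:L2}
 Let $f\colon Z\to Y$ be a morphism of smooth irreducible affine varieties,
 and let $\eta$ be a nowhere vanishing regular volume form on~$Z$. Suppose
 that
 \[
  \int_{f^{-1}(C)}\abs{\phi^s}^2\abs\eta^2<\infty
  \qquad\text{for every compact $C\subset Y$.}
 \]
 Then $[\eta\phi^s]$ generates a semisimple submodule of
 $\mathcal H^0f_+(\omega_Z\phi^s)$.
\end{proposition}

\begin{proof}
By resolution of singularities, $f=\bar f\circ j$, where $\bar f$ is
projective and $j\colon Z\to\bar Z$ embeds $Z$ in a smooth variety as the
complement of a simple normal crossing divisor. Put
$\mathcal M=\omega_Z\phi^s$ and $e=\eta\phi^s$. We claim that $e$ is a section
of the minimal extension $j_{!*}\mathcal M\subset j_*\mathcal M$.

Near a boundary point choose \'etale coordinates $x_i$ in which the boundary
is $x_1\cdots x_p=0$. Each $\phi_l$, and also $\eta/dx$, is a unit times a
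Laurent monomial in $x_1,\dots,x_p$. So
\[
 e=\psi\,x_1^{c_1}\cdots x_p^{c_p}\,dx,
\]
where $\psi$ is a product of complex powers of units. A compact neighbourhood
of the point has compact image in~$Y$, so $\prod\abs{x_i}^{2\re c_i}$ is
locally integrable. Thus $\re c_i>-1$ for all~$i$.

The quotient $j_*\mathcal M/j_{!*}\mathcal M$ is supported on the boundary, so
$(x_1\cdots x_p)^Ne$ lies in $j_{!*}\mathcal M$ for large~$N$. Use $dx$ to pass
to left modules. The operators $\partial_i'=\psi\,\partial_i\,\psi^{-1}$ have
regular algebraic coefficients, and
\[
 (\partial_1'\cdots\partial_p')^N(x_1\cdots x_p)^Ne
 =\prod_{i=1}^p(c_i+1)\cdots(c_i+N)\;e .
\]
The constant is non-zero, which proves the claim.

It follows that $[e]$ lies in the image of
\[
 \mathcal H^0\bar f_+j_{!*}\mathcal M\longrightarrow
 \mathcal H^0\bar f_+j_*\mathcal M=\mathcal H^0f_+\mathcal M .
\]
As $j_{!*}\mathcal M$ is simple and holonomic, this image is semisimple by
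Theorem~\ref{t:dec}.
\end{proof}

\section{Representations with an Invariant Polarisation}
\label{s:pol}

Assume that $W=U\oplus U^*$ for a unitary representation $U$ of~$H$, with
weights $w_1,\dots,w_n$. Then $\D$ is the ring of differential operators on
$U$, and we may take $P=U\times U$. The Hermitian metric identifies $P$ with
$W$ as a Euclidean space, with radial function
\[
 r^2(u,u')=\abs u^2+\abs{u'}^2 .
\]

Let $\xi_U$ be the derivative of the action
$\varphi(u)\mapsto\varphi(g^{-1}u)$ on functions. We have
\begin{equation}
 \label{e:mu}
 \mu_\chi(\xi)=\xi_U-\tfrac12\Tr_U\xi-\chi(\xi).
\end{equation}
Let $\kappa$ be the product of complex powers of characters of $G$ whose
logarithmic derivative is $\chi+\frac12\Tr_U$. The rules \eqref{e:ghat} are
then satisfied by
\[
 (\hat g\varphi)(u)=\kappa(g)^{-1}\varphi(g^{-1}u),
\]
an operator with kernel $\kappa(g)^{-1}\delta(u'-g^{-1}u)$.

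Consider the closed embedding
\[
 \iota\colon G\times U\to G\times P,\qquad \iota(g,u)=(g,u,g^{-1}u).
\]
Let $\D$ act on kernels from the left in the variable $u$, and from the right,
by formal transposes, in the variable~$u'$. Sending $F$ to the kernel of
$F(g)\hat g$ gives a homomorphism of $\cD$-modules
\begin{equation}
 \label{e:graph}
 \cK\longrightarrow\iota_+\bigl(\omega_{G\times U}\,\kappa^{-1}\bigr),
 \qquad 1\longmapsto[\kappa^{-1}dg\,du].
\end{equation}
The source is simple by Lemma~\ref{l:simple} and the target is simple by
Kashiwara's equivalence, so \eqref{e:graph} is an isomorphism. Therefore $\cA$
is the zeroth direct image of $\omega_{G\times U}\kappa^{-1}$ under
$f(g,u)=(u,g^{-1}u)$, and $\mathbf 1=[\kappa^{-1}dg\,du]$.

The function $e^{-r^2}$ has a positive lower bound on each compact subset
of~$P$. To apply Proposition~\ref{p:L2}, it is thus enough to show that
\[
 \mathcal Z=\int_{G\times U}e^{-r^2(u,\,g^{-1}u)}
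 \abs{\kappa(g)}^{-2}\abs{du}^2\abs{dg}^2
\]
is finite. Write $g=he^\lambda h'$ with $h,h'\in H$ and
$\lambda\in\mathfrak a$. The eigenvalues of $g^*g$ on $U$ are
$e^{2w_i(\lambda)}$, so in suitable unitary coordinates
\[
 r^2(u,g^{-1}u)=\sum_i\bigl(1+e^{-2w_i(\lambda)}\bigr)\abs{u_i}^2 .
\]
Also $\abs{\kappa(g)}^{-2}=\exp\bigl(-2\re\chi(\lambda)-\sum
w_i(\lambda)\bigr)$. Up to a constant factor, the integral over $U$ is
therefore
\begin{equation}
 \label{e:gauss}
 e^{-2\re\chi(\lambda)}\prod_{i=1}^n\frac1{2\cosh w_i(\lambda)} .
\end{equation}
In these coordinates the Haar measure of $G$ has density
$\prod_{\alpha>0}\sinh^2\alpha(\lambda)$. Hence
\begin{equation}
 \label{e:bound}
 \mathcal Z\leqslant\mathrm{const}\int_{\mathfrak a}
 e^{-2\Delta(\lambda)-2\re\chi(\lambda)}\,d\lambda .
\end{equation}
Under \eqref{e:hyp}, homogeneity bounds $\Delta(\lambda)+\re\chi(\lambda)$
below by a positive multiple of $\abs\lambda$, and the integral converges.
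Propositions \ref{p:L2} and~\ref{p:descent} now give

\begin{theorem}
 \label{t:pol}
 Let $U$ be a representation of a connected reductive group $G$ and let
 $W=U\oplus U^*$. If $\chi$ satisfies \eqref{e:hyp}, then $A_\chi$ is
 semisimple as a bimodule.
\end{theorem}

\begin{remark}
The diagram of length two $\C^k\rightleftarrows\C^m$ considered in \cite{KS}
has $G=\mathsf{GL}(k,\C)$ and $U=\Hom(\C^m,\C^k)$. Here
\[
 \Delta(\lambda)=\tfrac m2\sum_i\abs{\lambda_i}
 -\sum_{i<j}\abs{\lambda_i-\lambda_j}
 \geqslant\bigl(\tfrac m2-k+1\bigr)\sum_i\abs{\lambda_i},
\]
so the theorem applies to $\chi=c\Tr$ when $\abs{\re c}<\frac m2-k+1$. For
$k=1$, $m\geqslant2$ and $c=-m/2$, the algebra $A_\chi$ is the ring of
differential operators on $\mathbb P^{m-1}$. This is an infinite-dimensional
domain which acts on the constants, so it is not simple. The strict inequality
in \eqref{e:hyp} is therefore needed.
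\end{remark}

\section{General Quaternionic Representations}
\label{s:gen}

An invariant polarisation need not exist. For example, the orthogonal diagrams
of length two in \cite{KS} give $H=\mathsf{Sp}(k)$ acting on
$\C^{2k}\otimes\C^m$, and there is none when $m$ is odd. However, the maximal
torus always preserves a polarisation, and this turns out to be sufficient.

\begin{theorem}
 \label{t:main}
 Let $W$ be a quaternionic representation of a compact connected group, and
 suppose that $\chi$ satisfies \eqref{e:hyp}. Then $A_\chi$ is semisimple as a
 bimodule. In particular, every quotient of $A_\chi$ that is a domain is a
 simple ring.
\end{theorem}

\begin{proof}
Let $N_\pm$ be the unipotent radicals of opposite Borel subgroups
containing~$T$. We use a smooth toroidal compactification
$j\colon G\to\bar G$, see \cite[\S6.2]{BrK}. This is a smooth projective
$G\times G$-variety in which the complement of $G$ is a divisor. It is covered
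by translates of affine open sets
\[
 O=N_-\times S\times N_+,
\]
where $S\supset T$ is a smooth affine toric variety and $O\cap G$ is the big
cell $N_-TN_+$. We regard $\cD$-modules on $\bar G\times P$ as sheaves of
$\cD_{\bar G}\otimes R$-modules on~$\bar G$. Let $e=1\,dg$, a section of
$j_*\cK$. The main point is that $e$ lies in $j_{!*}\cK$.

On the big cell $dg=\gamma(t)\,dn_-\,dt\,dn_+$, where $dn_\pm$ and $dt$ are
invariant forms and the character $\gamma$ is, up to sign, the sum of the
positive roots. Let $\cK_T$ be the module of \S\ref{s:lift} for $T$ and the
restriction of~$\chi$. Choose a $T$-invariant splitting $W=U\oplus U^*$. By
\eqref{e:graph}, $\cK_T$, considered as a $\cD(S)\otimes R$-module, is the
direct image of $\omega_{T\times U}\kappa^{-1}$ under
\[
 T\times U\to S\times P,\qquad (t,u)\mapsto(t,u,t^{-1}u).
\]
The integral of $e^{-r^2}\abs{\gamma\kappa^{-1}dt\,du}^2$ is a constant
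multiple of the integral over $\mathfrak a$ of \eqref{e:gauss} times
$\abs{\gamma(e^\lambda)}^2$. Since
$\abs{\gamma(e^\lambda)}\leqslant\exp\sum_{\alpha>0}\abs{\alpha(\lambda)}$,
it is again bounded by the right-hand side of~\eqref{e:bound}. By
Proposition~\ref{p:L2}, the section $\gamma\,dt$ generates a semisimple
$\cD(S)\otimes R$-submodule of~$\cK_T$.

Next we compare $\cK$ with $\cK_T$. On the big cell write
\[
 F(n_-tn_+)=n_-\cdot F'(n_-,t,n_+).
\]
In terms of $F'$, the action of $a,b\in\D$ becomes
\[
 F'\longmapsto(n_-^{-1}\cdot a)\,F'\,\bigl(t\cdot(n_+\cdot b)\bigr).
\]
Along a curve, put $\xi_-=n_-^{-1}\dot n_-$, $\xi_0=\dot t\,t^{-1}$ and
$\xi_+=\dot n_+n_+^{-1}$. By \eqref{e:K}, the covariant derivative becomes
\[
 F'\longmapsto\dot F'+F'\mu_\chi(\xi_0)
 +\mu_\chi(\xi_-)F'+F'\bigl(t\cdot\mu_\chi(\xi_+)\bigr).
\]
The first two terms give the connection on the external product
\[
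 \C[N_-]\boxtimes\cK_T\boxtimes\C[N_+].
\]
The other two are the actions on this product of elements of
$\C[N_-\times N_+]\otimes R$. Moreover, the two actions of
$\C[N_-\times N_+]\otimes R$ differ by an automorphism of that algebra. So the
two $\cD(O)\otimes R$-module structures yield the same algebra of operators,
and have the same submodules.

Under this comparison $e$ corresponds to
$dn_-\boxtimes\gamma\,dt\boxtimes dn_+$. The modules $\C[N_\pm]$ are simple
with only scalar endomorphisms, so $e$ generates a semisimple submodule of
$j_*\cK$ over~$O$. By Lemma~\ref{l:simple}, the only simple submodule there is
$j_{!*}\cK$. Thus $e\in j_{!*}\cK$ over~$O$. The action \eqref{e:action} fixes
$e$ and carries submodules to submodules, so the same holds over every
translate of~$O$, and hence over~$\bar G$.

Finally, let $p\colon\bar G\times P\to P$ be the projection. The class
$\mathbf 1=[e]$ lies in the image of
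\[
 \mathcal H^0p_+j_{!*}\cK\longrightarrow\mathcal H^0p_+j_*\cK=\cA ,
\]
which is semisimple by Theorem~\ref{t:dec}. Proposition~\ref{p:descent}
completes the proof.
\end{proof}

\section{Canonical Quantisations of Quiver Varieties}
\label{s:quiver}

Consider a finite quiver with vertex set $I$, where loops and multiple arrows
are allowed. Fix dimensions $v_i$ and framings $d_i$ for $i\in I$. Following
\cite{CB}, adjoin a vertex $\infty$ with $v_\infty=1$ and $d_i$ arrows from
$\infty$ to~$i$. Summing over the arrows of the extended quiver, put
\begin{gather*}
 U=\bigoplus_{i\to j}\Hom(\C^{v_i},\C^{v_j}),\qquad
 G=\prod_{i\in I}\mathsf{GL}(v_i,\C),\\
 (b,c)=2\sum_ib_ic_i-\sum_{i\to j}(b_ic_j+b_jc_i).
\end{gather*}
Write $e_i$ for the coordinate vectors and let $W=U\oplus U^*$. For a generic
character $\theta$ of $G$, the Nakajima variety \cite{Na} is
\[
 M=\mu_\C^{-1}(0)^{\theta\text{-ss}}/G .
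\]
We assume that it is non-empty. Stable representations are indecomposable, so
$v$ has connected support in the extended quiver. We need three known facts,
which are collected in \cite[\S2]{BL}.

\begin{enumerate}
\item[(a)] The variety $M$ is smooth, connected and projective over
$\Spec\C[W]^G$. It is a conical symplectic resolution of $X=\Spec\C[M]$.

\item[(b)] Suppose there is no loop at $i\in I$. Replacing $v$ by
$v-(v,e_i)e_i$ and reflecting $\theta$ does not change $M$, up to an
isomorphism preserving the symplectic form and the scaling action. These are
the isomorphisms of Lusztig, Maffei and Nakajima.

\item[(c)] Quantum Hamiltonian reduction by $\mu_\chi$ over the semistable
locus gives a quantisation of~$M$. Its global sections form a filtered algebra
$B_\chi$ with associated graded algebra $\C[M]$. There is a filtered
homomorphism $A_\chi\to B_\chi$ which induces the pull-back $\C[W]^G\to\C[M]$
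on symbols.
\end{enumerate}

The \emph{canonical quantisation} of $X$ is, by definition, the algebra of
global sections of the quantisation of $M$ with period zero. It depends only
on $M$ with its symplectic form and scaling action. Since we use the
symmetrised moment map, it equals $B_0$, by \cite[\S\S2.3, 5.4]{Lo1}.

\begin{theorem}
 \label{t:quiver}
 For every non-empty Nakajima variety $M$ as above, the canonical quantisation
 of $X=\Spec\C[M]$ is a simple ring.
\end{theorem}

\begin{proof}
If $(v,e_i)>0$ for some $i\in I$, then there is no loop at $i$, and (b) lowers
$\sum v_i$. After finitely many steps we may assume that
\begin{equation}
 \label{e:dom}
 (v,e_i)\leqslant0\qquad\text{for all $i\in I$.}
\end{equation}
Discard the vertices with $v_i=0$.

Let $b$ be an integer vector with $0\leqslant b\leqslant v$ and $b\ne0,v$, and
put $x_i=b_i/v_i$. Expanding both sides verifies the identity, familiar from
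\cite{Ka},
\[
 (b,v-b)=\sum_i(v,e_i)\,v_i\,x_i(1-x_i)
 +\tfrac12\sum_{i\ne j}(e_i,e_j)\,v_iv_j\,(x_i-x_j)^2 .
\]
Now $x_\infty$ is $0$ or $1$, so the first sum is at most $0$
by~\eqref{e:dom}. For the same reason the $x_i$ cannot all be equal. The
support of $v$ is connected, so the second sum is negative. Thus $(b,v-b)<0$.

Given $\lambda\in\mathfrak a$, assign the eigenvalue $0$ to the
vertex~$\infty$. For $\tau\in\mathbb R$, let $b_i^\tau$ be the number of
eigenvalues of $\lambda$ at $i$ which exceed~$\tau$. The distance between two
real numbers is the measure of the set of $\tau$ separating them. Applying
this to each weight and each root gives
\[
 2\Delta(\lambda)=-\int_{\mathbb R}(b^\tau,v-b^\tau)\,d\tau .
\]
If $\lambda\ne0$, then $b^\tau\ne0,v$ on an interval, so $\Delta(\lambda)>0$.
By Theorem~\ref{t:pol}, $A_0$ is semisimple as a bimodule.
Lemma~\ref{l:finite} below now shows that $B_0$ is simple.
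\end{proof}

It remains to justify the last step.

\begin{lemma}
 \label{l:finite}
 If $A_\chi$ is semisimple as a bimodule, then $B_\chi$ is simple.
\end{lemma}

\begin{proof}
The algebra $B=B_\chi$ is a domain, since $\C[M]$ is one. The image $B'$ of
$A_\chi$ in $B$ is therefore simple. Let $m=\dim X$. If $m=0$ then $B=\C$, so
assume $m>0$.

By (a), $\C[M]$ is finite over the image of $\C[W]^G$, so that image has Krull
dimension~$m$. By (c), $\dim(B'\cap B_{\leqslant k})\geqslant ck^m$ for some
$c>0$ and all large~$k$. Let $J\subset B$ be a non-zero ideal. The associated
graded algebra of $B/J$ is a proper quotient of the domain $\C[M]$, so
$\dim(B/J)_{\leqslant k}=O(k^{m-1})$. Hence $B'\to B/J$ is not injective. As
$B'$ is simple, $1\in J$.
\end{proof}

\section{Differential Operators on Rings of Invariants}
\label{s:diff}

In this section $G$ is a reductive group, not necessarily connected. Weights,
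roots and $\mathfrak a$ refer to its identity component~$G^0$. We write
$\cD(U\git G)$ for the ring of differential operators on $\C[U]^G$. It is a
domain, because it embeds in the ring of differential operators on the field
of fractions.

\begin{theorem}
 \label{t:LS}
 Let $U$ be a representation of $G$ with weights $w_1,\dots,w_n$. Suppose that
 \begin{equation}
  \label{e:LS}
  \sum_{i=1}^n\max\{w_i(\lambda),0\}>\sum_{\alpha>0}\abs{\alpha(\lambda)}
  \qquad\text{for all non-zero $\lambda\in\mathfrak a$.}
 \end{equation}
 Then $\cD(U\git G)$ is a simple ring.
\end{theorem}

\begin{proof}
Form $A_\chi$ for $G^0$ with $\chi=-\frac12\Tr_U$. Condition \eqref{e:LS} for
$\lambda$ and $-\lambda$ is exactly \eqref{e:hyp}. By \eqref{e:mu} we have
$\mu_\chi(\xi)=\xi_U$, so $A_\chi$ acts on $\C[U]^{G^0}$ by differential
operators. Its image $B\subset\cD(U\git G^0)$ is a domain, and so it is simple
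by Theorem~\ref{t:pol}.

The group $G/G^0$ induces a finite group $\Gamma$ of automorphisms of~$B$. A
unit of $B$ has order zero and is then a constant, so no non-trivial element of
$\Gamma$ is inner. In characteristic zero, the fixed ring of a simple unital
ring under a finite group of outer automorphisms is simple
\cite[Chapter~2]{Mon}. Thus $B^\Gamma$ is simple. Its action on $\C[U]^G$
embeds it in $\cD(U\git G)$ as a subring containing~$\C[U]^G$.

Let $J$ be a non-zero ideal of $\cD(U\git G)$. A non-zero element of $J$ of
least order commutes with all functions, so it is itself a function. Hence
$J\cap B^\Gamma\ne0$, and $1\in J$.
\end{proof}

For connected semisimple $G$ the weights sum to zero, and \eqref{e:LS} reads
\begin{equation}
 \label{e:ss}
 \sum_{i=1}^n\abs{w_i(\lambda)}>\sum_{\alpha\in\Phi}\abs{\alpha(\lambda)},
\end{equation}
where $\Phi$ is the set of all roots. This is easy to check in large families.

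\begin{theorem}
 \label{t:cases}
 The ring $\cD(U\git G)$ is simple in each of the following cases.
 \begin{enumerate}
 \item[(i)] $G$ is a connected simple group of adjoint type $A$, $D$ or $E$,
 and $U$ is any representation.
 \item[(ii)] $G$ is any connected simple group, and $U/U^G$ lies outside a
 finite set of representations depending on~$G$.
 \item[(iii)] $G=\mathsf{SL}(m,\C)$ and $U=S^d\C^m$, for any $m\geqslant2$ and
 $d\geqslant1$.
 \end{enumerate}
\end{theorem}

\begin{proof}
(i) We may assume that $G$ acts non-trivially. The weights of $U$ lie in the
root lattice. In the simply-laced case every non-zero dominant element of that
lattice dominates the highest root, so every root is a weight of~$U$. Remove
one copy of $\Phi$ from the non-zero weights of~$U$. If anything remains, it
is invariant under the Weyl group and so spans $\mathfrak a^*$, and
\eqref{e:ss} holds. Otherwise $U=\g\oplus U^G$. Then $U\git G$ is an affine
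space, by Chevalley's theorem, and $\cD(U\git G)$ is a Weyl algebra.

(ii) Define the index $\ell$ of $U$ by
$\sum w_i(\lambda)^2=\ell\sum_{\Phi}\alpha(\lambda)^2$. The Cauchy--Schwarz
inequality gives
\[
 \sum_i\abs{w_i(\lambda)}\geqslant\Bigl(\sum_iw_i(\lambda)^2\Bigr)^{1/2}
 \geqslant\bigl(\ell/\abs\Phi\bigr)^{1/2}
 \sum_{\alpha\in\Phi}\abs{\alpha(\lambda)} .
\]
So \eqref{e:ss} holds when $\ell>\abs\Phi$. The index is additive, is positive
on non-trivial irreducible representations, and tends to infinity with the
highest weight. Only finitely many representations without trivial summands
therefore have $\ell\leqslant\abs\Phi$.

(iii) For $d\leqslant2$ the quotient is a point or a line. Let $d\geqslant3$
and put $\sigma=\sum_{i<j}\abs{\lambda_i-\lambda_j}$. We must show that
$\sum\abs{w_i(\lambda)}>2\sigma$. The weights $(d-1)\lambda_i+\lambda_j$,
$i\ne j$, taken in pairs, contribute at least $(d-2)\sigma$. The weights
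$d\lambda_i$ contribute at least $d\sigma/(m-1)$. This suffices unless $d=3$
and $m\geqslant4$. In that case, sum the inequality
\[
 \abs{\lambda_i-\lambda_j}\leqslant
 \abs{\lambda_i+\lambda_k+\lambda_l}+\abs{\lambda_j+\lambda_k+\lambda_l}
\]
over disjoint pairs $\{i,j\}$ and $\{k,l\}$. Each term on the left occurs
$\binom{m-2}2$ times and each triple occurs $3(m-3)$ times. So the weights with
three distinct indices contribute at least $(m-2)\sigma/6$. Finally,
$\frac3{m-1}+\frac{m-2}6\geqslant\sqrt2-\frac16>1$.
\end{proof}

Case (i) includes the invariants of any number of square matrices of any size
under simultaneous conjugation.

\begin{remark}
The remaining small representations cannot all be handled by the same
argument. Take $G=\mathsf{SO}(4,\C)$ and $U=\C^4$, for which \eqref{e:ss}
fails. The invariant operators are generated by the copy of
$\mathfrak{sl}(2,\C)$ containing the quadratic form and the Laplacian, and
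$\C[U]^G$ is the Verma module of lowest weight~$2$. So the ring $B$ in the
proof of Theorem~\ref{t:LS} is the enveloping algebra modulo the Casimir
element. It has a one-dimensional representation and is not simple, although
the larger ring $\cD(U\git G)=\cD(\C)$ is. A proof of the full conjecture will
have to use operators on the quotient that do not come from invariant
operators on~$U$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} D.~Barlet and M.~Kashiwara, \emph{Le r\'eseau $L^2$ d'un
syst\`eme holonome r\'egulier}, Invent. Math. \textbf{86} (1986), 35--62.

\bibitem{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's conjecture for
quantized quiver varieties}, Invent. Math. \textbf{223} (2021), 1097--1226.

\bibitem{BrK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in
geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for
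representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

\bibitem{Ga} D.~Gaiotto, \emph{Sphere quantization of Higgs and Coulomb
branches and Analytic Symplectic Duality}, arXiv:2307.12396.

\bibitem{GHRWZ} D.~Gaiotto, J.~Hilburn, J.~Redondo-Yuste, B.~Webster and
Z.~Zhou, \emph{Twisted traces on abelian quantum Higgs and Coulomb branches},
arXiv:2308.15198.

\bibitem{GW} D.~Gaiotto and E.~Witten, \emph{S-duality of boundary conditions
in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys.
\textbf{13} (2009), 721--896.

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules,
perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser,
2008.

\bibitem{Ka} V.~G. Kac, \emph{Infinite root systems, representations of graphs
and invariant theory}, Invent. Math. \textbf{56} (1980), 57--92.

\bibitem{KS} P.~Kobak and A.~Swann, \emph{HyperK\"ahler potentials via
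finite-dimensional quotients}, Geom. Dedicata \textbf{88} (2001), 1--19.

\bibitem{LS} T.~Levasseur and J.~T. Stafford, \emph{Rings of differential
operators on classical rings of invariants}, Mem. Amer. Math. Soc. \textbf{81}
(1989), no.~412.

\bibitem{Lo1} I.~Losev, \emph{Isomorphisms of quantizations via quantization
of resolutions}, Adv. Math. \textbf{231} (2012), 1216--1270.

\bibitem{Lo2} I.~Losev, \emph{Representation theory of quantized Gieseker
varieties, I}, in: Lie groups, geometry, and representation theory, Progr.
Math. 326, Birkh\"auser, 2018.

\bibitem{LMM} I.~Losev, L.~Mason-Brown and D.~Matvieievskyi, \emph{Unipotent
ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem{MM} L.~Mason-Brown and D.~Matvieievskyi, \emph{Unipotent ideals for
spin and exceptional groups}, J. Algebra \textbf{615} (2023).

\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Compatibility of $t$-structures
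for quantum symplectic resolutions}, Duke Math. J. \textbf{165} (2016),
2529--2585.

\bibitem{Mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem{Mon} S.~Montgomery, \emph{Fixed rings of finite automorphism groups
of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

\bibitem{MV} I.~M. Musson and M.~Van den Bergh, \emph{Invariants under tori of
rings of differential operators and related topics}, Mem. Amer. Math. Soc.
\textbf{136} (1998), no.~650.

\bibitem{Na} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties,
and Kac--Moody algebras}, Duke Math. J. \textbf{76} (1994), 365--416.

\bibitem{Sc} G.~W. Schwarz, \emph{Finite-dimensional representations of
invariant differential operators}, J. Algebra \textbf{258} (2002), 160--204.

\bibitem{SV} K.~E. Smith and M.~Van den Bergh, \emph{Simplicity of rings of
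differential operators in prime characteristic}, Proc. London Math. Soc.
\textbf{75} (1997), 32--62.

\bibitem{VdB} M.~Van den Bergh, \emph{Some rings of differential operators for
$\mathrm{Sl}_2$-invariants are simple}, J. Pure Appl. Algebra \textbf{107}
(1996), 309--335.

\bibitem{Wa} N.~R. Wallach, \emph{Invariant differential operators on a
reductive Lie algebra and Weyl group representations}, J. Amer. Math. Soc.
\textbf{6} (1993), 779--816.

\end{thebibliography}
\end{document}
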